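\documentclass[11pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PSU}{\operatorname{PSU}}
\newcommand{\MC}{\operatorname{MC}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tG}{\widetilde{G}}

\begin{document}

\title{Fully symmetric free actions on handlebodies}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $G$ be $\PSL(n,q)$ or $\PSU(n,q)$, where $q\geq 17$ and $n$ exceeds an
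absolute constant. Then $G$ has at least $|G|^{1/2200}$ weakly inequivalent
free actions on the handlebody of minimal genus $|G|+1$, and they can be
chosen so that every homeomorphism of the quotient handlebody lifts. In
algebraic terms, the free group of rank two has at least $|G|^{1/2200}$
characteristic subgroups with quotient $G$. Thus all of these simple groups
are characteristic quotients of $F_2$, and their number of $T_2$-systems is
$q^{\Theta(n^2)}$, although Higman's commutator invariant takes only
$q^{O(n)}$ values. The construction applies Katz's middle convolution to
induced representations that come from the modular group.
\end{abstract}

\maketitle

\section*{Introduction}

McCullough and Wanderley \cite{MW1} showed that classifying the free
actions of a finite group $G$ on $3$-dimensional handlebodies amounts to
classifying the generating vectors of $G$ up to Nielsen equivalence. All
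the inequivalent actions that they found have the least possible genus.
For a nonabelian simple group this genus is $|G|+1$, and the weak
equivalence classes of actions on it are the \emph{$T_2$-systems} of $G$:
the orbits of $\Aut(F_2)$ on the normal subgroups of the free group $F_2$
with quotient $G$. This paper concerns the number of these classes.

The standard way to tell them apart is Higman's invariant, the conjugacy
class of the commutator of a generating pair, taken up to inversion and
automorphisms. By counting its values, Guralnick and Pak \cite{GP} showed
that the number of $T_2$-systems of $\PSL(2,p)$ tends to infinity with $p$,
and Garion and Shalev \cite{GS} did the same for all finite simple groups.
McCullough and Wanderley \cite{MW2} conjectured that for $\SL(2,q)$ the
commutator is a complete invariant. For large prime fields this is now a
theorem, by work of Bourgain, Gamburd and Sarnak \cite{BGS},
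Kingsbury-Neuschotz \cite{KN}, and Chen \cite{Chen1,Chen2}.

We will see that in large rank the commutator is very far from complete.
The group $\PSL(n,q)$ has order about $q^{n^2}$ but only $O(q^{n})$
conjugacy classes, so Higman's invariant cannot detect more than $O(q^{n})$
actions. We prove that for $q\geq17$ the true number is at least a fixed
positive power of $|G|$. Since it is at most $|G|$, this determines its
logarithm up to a constant factor.

The classes that we construct are as small as possible: each is a single
normal subgroup of $F_2$, which is therefore characteristic. Even the
existence of finite simple characteristic quotients of $F_2$ was
established only recently, by Chen, Lubotzky and Tiep \cite{CLT}, who
obtained groups $\PSL(3,q)$ and $\PSU(3,q)$ from the Burau representation.
Theirs is the closest earlier work. For closed surface groups, Funar and
Lochak \cite{FL} had obtained finite simple characteristic quotients from
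quantum representations. A free group of rank at least three is
conjectured to have none \cite{Lubotzky}, and Hanany \cite{Hanany} has
proved that for fixed $n$ it has only finitely many of the form
$\PSL(n,p)$.

Our construction has two steps. The first uses the familiar fact that
$\Aut(F_2)$ is commensurable with the mapping class group of the
five-punctured sphere (see \cite{DFG}), where one can forget a puncture.
This yields families of representations of $F_2$ that are invariant under
all automorphisms and have a number of parameters quadratic in the
dimension. These representations are induced, so their images lie in wreath
products and are far from simple. The second step is an invertible
operation that preserves the invariance and destroys the induced structure.
It is composed of two of Katz's middle convolutions \cite{Katz}. The
algebraic form of middle convolution and its compatibility with the braid
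group are due to Dettweiler and Reiter \cite{DR}, and our description of it
by rescaling a triangular matrix is close to that of Boalch \cite{Boalch}.
Both steps will be carried out from the beginning, in matrix terms. The
only deep results that we quote concern the maximal subgroups of classical
groups.

The results are stated in section~\ref{sec:results}, and in
section~\ref{sec:triples} they are translated into a problem about triples
of involutions. Middle convolution is treated in section~\ref{sec:MC}. The
induced triples are described in section~\ref{sec:induced}, and enough of
them are produced in section~\ref{sec:modular}. In
section~\ref{sec:generation} we identify the groups generated and finish
the proofs. Section~\ref{sec:questions} lists what we have not been able to
do.

\section[Results]{Statement of results}\label{sec:results}

By an \emph{action} we mean a free orientation-preserving action of a
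finite group $G$ on an orientable $3$-dimensional handlebody. Two actions
are \emph{weakly equivalent} if they become conjugate after one of them is
changed by an automorphism of $G$. The quotient of an action is again a
handlebody $W$, and the action is determined by a surjection
$\phi\colon\pi_1(W)\to G$.

Suppose that $G$ is noncyclic and generated by two elements. Then its
actions of minimal genus are those with $\pi_1(W)=F_2$, and that genus is
$|G|+1$. Let $w(G)$ be the number of their weak equivalence classes, which
is called $w(0)$ in \cite{MW1}. By \cite[section~2]{MW1}, two such actions
are weakly equivalent exactly when an automorphism of $F_2$ carries the
kernel of one surjection to the kernel of the other, and every automorphism
of $F_2$ is induced by a homeomorphism of $W$.

Call an action \emph{fully symmetric} if every homeomorphism of $W$ lifts
to the covering handlebody, that is, if $\ker\phi$ is characteristic. Let
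$c(G)$ be the number of characteristic subgroups of $F_2$ with quotient
isomorphic to $G$. It is also the number of weak equivalence classes of
fully symmetric minimal genus actions. Since $\Aut(G)$ acts freely on
generating pairs, for nonabelian simple $G$ we have
\[ c(G)\leq w(G)\leq |G|^2/|\Aut(G)|\leq |G|\ . \]
All constants implied by our notation are absolute. In particular, they do
not depend on $q$.

\begin{theorem}\label{thm:main}
There is a constant $n_0$ such that if $n\geq n_0$, $q\geq17$ is a prime
power, and $G$ is $\PSL(n,q)$ or $\PSU(n,q)$, then
\[ c(G)\;\geq\; q^{\,n^2/2178-O(n)}\;\geq\;|G|^{1/2200}\ . \]
\end{theorem}

For $G$ as in the theorem, write $\tG$ for $\SL(n,q)$ or $\SU(n,q)$
respectively. The commutator of two elements of $G$ has a well-defined lift
to $\tG$, and its conjugacy class gives a refinement of Higman's invariant.

\begin{corollary}\label{coro:main}
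Let $G$ be as in theorem~\ref{thm:main}.
\begin{enumerate}
\item[(a)] $G$ is a characteristic quotient of $F_2$, and so is the direct
power $G^t$ for every $t\leq |G|^{1/2200}$.
\item[(b)] $|G|^{1/2200}\leq w(G)\leq |G|$.
\item[(c)] There are at least $|G|^{1/2200}$ generating pairs of $G$ which
have the same commutator in $\tG$ and define pairwise weakly inequivalent
actions.
\end{enumerate}
\end{corollary}

\noindent No effort has been made to optimize the exponent.

\section[Triples of involutions]{Free actions and triples of involutions}
\label{sec:triples}

In this section we fix notation and reduce theorem~\ref{thm:main} to the
construction of certain triples of matrices.

Fix $q\geq17$. In the \emph{linear case}, $G=\PSL(n,q)$, put $k=\F_q$ and
let $\nu\in k^*$ have order $q-1$. In the \emph{unitary case},
$G=\PSU(n,q)$, put $k=\F_{q^2}$, let $\nu\in k^*$ have order $q+1$, and
write $\overline{\alpha}=\alpha^q$. In both cases $K$ is an algebraic
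closure of $k$, and
\[ \xi=-\nu^3\ . \]

\begin{lemma}\label{lem:xi}
We have $\xi^4\neq1$, and no nontrivial automorphism of $k$ fixes $\xi$. In
the linear case, no automorphism of $k$ sends $\xi$ to $\xi^{-1}$.
\end{lemma}

\begin{proof}
It suffices to prove these assertions for $\nu^3$, whose order is at least
$(q-1)/3>\sqrt q+1>4$. In the linear case, an element of a proper subfield
has order less than $\sqrt q$. So an automorphism that inverts $\nu^3$ has
order at most~$2$, and then the order of $\nu^3$ would divide $2$ or
$\sqrt q+1$. In the unitary case, a proper subfield of $k$ either lies in
$\F_q$, or has $a^2$ elements where $q=a^s$ and $s\geq3$ is odd. An element
of it whose order divides $q+1$ has order dividing $2$ or $a+1$
respectively.
\end{proof}

A \emph{triple} is a sequence $A=(A_1,A_2,A_3)$ of invertible operators on
a finite-dimensional $k$-space. It is a triple of \emph{involutions} if
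each $A_i^2=1$. We write $A\cong B$ for simultaneous conjugacy, and call
$A$ \emph{irreducible} if it is irreducible over $K$. Put
\begin{align*}
\pi(A)&=A_1A_2A_3\ , & \beta A&=(A_1A_2A_1^{-1},A_1,A_3)\ ,\\
A^\dagger&=(A_3^\top,A_2^\top,A_1^\top)\ , &
A^\vee&=(A_3^{-1},A_2^{-1},A_1^{-1})\ .
\end{align*}
We call $A$ \emph{symmetric} if $\beta A\cong A\cong A^\dagger$. In the
unitary case, we call $A$ \emph{unitary} if it is conjugate to
$(\overline{A}{}^\vee)^\dagger$, the triple with entries
$\overline{A}{}_i^{-\top}$. An irreducible unitary triple preserves a
nondegenerate sesquilinear form. This form is unique up to a scalar, so it
can be scaled to be Hermitian.

\begin{lemma}\label{lem:characteristic}
Let $C$ be a symmetric triple of involutions that generates $\tG$. Then the
images of $C_1C_2$ and $C_2C_3$ generate $G$, and the kernel of the
resulting surjection $F_2\to G$ is characteristic. At most $q^{O(1)}$
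conjugacy classes of such triples give the same kernel.
\end{lemma}

\begin{proof}
The elements $x=C_1C_2$ and $y=C_2C_3$ generate a subgroup of index at
most~$2$ in the perfect group $\tG$, so they generate $\tG$. The pairs
obtained in the same way from $\beta C$ and $C^\dagger$ are $(x,xy)$ and
$(y^\top,x^\top)$. The latter is the image of $(y^{-1},x^{-1})$ under the
inverse transpose automorphism. So the kernel of $F_2\to\PGL(n,k)$ is
invariant under the substitutions $(x,y)\mapsto(x,xy)$ and
$(x,y)\mapsto(y^{-1},x^{-1})$. Their images generate $\GL(2,\Z)$, which is
$\Out(F_2)$ by Nielsen's theorem, so the kernel is characteristic.

The kernel determines the pair in $G$ up to $\Aut(G)$. The image of $C_2$
is the only element of $G$ that conjugates both members of the pair to
their inverses, so the pair determines the image of $C$ in $G$. The number
of conjugacy classes in question is therefore at most
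$|\Out(G)|\,|Z(\tG)|^3\leq q^{O(1)}$.
\end{proof}

\section{Middle convolution}\label{sec:MC}

Here we describe middle convolution, and use it in
proposition~\ref{prop:Theta} to turn one triple of involutions into
another. Lemmas~\ref{lem:systems} and~\ref{lem:MC} are versions of known
facts \cite{Katz,DR,Boalch}. We include their short proofs because the
conventions matter.

A \emph{system} is a space $U=U_1\oplus U_2\oplus U_3$ with an endomorphism
$M=(M_{ij})$ for which each $1+M_{ii}$ is invertible. It is \emph{simple}
if, over $K$, the only $M$-invariant subspaces of the form
$U_1'\oplus U_2'\oplus U_3'$ with $U_i'\subseteq U_i$ are $0$ and~$U$.

Given a triple $A$ on $V$, factor $A_i-1=b_ia_i$ with $a_i\colon V\to U_i$
surjective and $b_i\colon U_i\to V$ injective. Then $M_{ij}=a_ib_j$ is a
system, well-defined up to isomorphism, and $1+M_{ii}$ is the action of
$A_i$ on the image of $A_i-1$. Conversely, given a system, let $p_i$ be the
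projection to $U_i$. The invertible operators $\widehat A_i=1+p_iM$ fix
$\ker M$ pointwise, so they induce a triple on $U/\ker M$. Call a triple
\emph{admissible} if it is irreducible and each $A_i-1$ has rank at
least~$2$.

\begin{lemma}\label{lem:systems}
These constructions are inverse bijections between the conjugacy classes of
admissible triples and the isomorphism classes of simple systems with all
$\dim U_i\geq2$.
\end{lemma}

\begin{proof}
Both constructions commute with extension of scalars, so invariant
subspaces may be taken over $K$. Let $A$ be admissible. By irreducibility,
$b=\sum b_i\colon U\to V$ is surjective and $a=(a_i)\colon V\to U$ is
injective. As $M=ab$ and $b\widehat A_i=A_ib$, the triple on $U/\ker M$ is
conjugate to $A$. If $U'=\bigoplus U_i'$ is invariant, then $V'=bU'$
satisfies $a_iV'\subseteq U_i'$, so it is invariant under $A$. If $V'=0$
then $U'=0$, and if $V'=V$ then $U'=U$.

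Now let $M$ be simple, with all $\dim U_i\geq2$. Then $M\neq0$, so the
invariant subspaces $\bigoplus(U_i\cap\ker M)$ and $\bigoplus p_iMU$ are
$0$ and $U$. That is, with $V=U/\ker M$, the natural maps
$b_i\colon U_i\to V$ are injective and the maps $a_i=p_iM$ are surjective.
So the triple on $V$ has system $M$. If $V'\subseteq V$ is invariant, then
so is $\bigoplus a_iV'$. If the latter is $0$ then $V'=0$, and if it is $U$
then $V'\supseteq\sum b_iU_i=V$.
\end{proof}

For $\lambda\in k^*$, form a new system from $M$ by multiplying each
$1+M_{ii}$, and each $M_{ij}$ with $i>j$, by $\lambda$, and leaving the
$M_{ij}$ with $i<j$ alone. This does not change the invariant subspaces of
the form $\bigoplus U_i'$. By lemma~\ref{lem:systems}, it defines a
permutation $\MC_\lambda$ of the conjugacy classes of admissible triples,
with inverse $\MC_{1/\lambda}$. It preserves the rank of $A_i-1$, and
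multiplies the action of $A_i$ on the image of $A_i-1$ by $\lambda$.

\begin{lemma}\label{lem:MC}
Let $A$ be an admissible triple on $V$, and let $B=\MC_\lambda(A)$, where
$\lambda\neq1$. Put $u=\sum\rank(A_i-1)$ and
$g=\dim\ker(\pi(A)-\lambda^{-1})$.
\begin{enumerate}
\item[(a)] $\beta B\cong\MC_\lambda(\beta A)$,
$B^\dagger\cong\MC_\lambda(A^\dagger)$, and
$B^\vee\cong\MC_{1/\lambda}(A^\vee)$.
\item[(b)] $B$ has dimension $u-g$. The eigenvalues of $\pi(B)$, with
multiplicity, are obtained by multiplying those of $\pi(A)$ by $\lambda$,
adjoining $u-\dim V$ copies of $\lambda$, and deleting $g$ copies of $1$.
\item[(c)] $\dim\ker(\pi(B)-\lambda)\geq u-\dim V$. If
$\alpha\neq1,\lambda^{-1}$, then
$\ker(\pi(B)-\lambda\alpha)$ and $\ker(\pi(A)-\alpha)$ have the same
dimension.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Delta_i=1+M_{ii}$, so that $A_i^{-1}=1-b_i\Delta_i^{-1}a_i$. Using
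the factorization $A_1A_2A_1^{-1}-1=(A_1b_2)(a_2A_1^{-1})$, we find that the
system of $\beta A$ is
\[
\begin{pmatrix}
M_{22}&M_{21}\Delta_1^{-1}&M_{23}-M_{21}\Delta_1^{-1}M_{13}\\
\Delta_1M_{12}&M_{11}&M_{13}\\
M_{32}+M_{31}M_{12}&M_{31}&M_{33}
\end{pmatrix}.
\]
When the $\Delta_i$ and the $M_{ij}$ with $i>j$ are multiplied by
$\lambda$, the entries of this matrix below the diagonal are multiplied by
$\lambda$ and those above it are unchanged. This proves the first assertion
of (a). The second holds because the $(i,j)$ block for $A^\dagger$ is
$M_{4-j,4-i}^\top$. For $A^\vee$, the $(4-i,4-j)$ block is
$-\Delta_i^{-1}M_{ij}$. It is multiplied by $\lambda^{-1}$ if $i<j$ and is
unchanged if $i>j$, while $1-\Delta_i^{-1}M_{ii}=\Delta_i^{-1}$ is
multiplied by $\lambda^{-1}$. This proves the third.

Write $M=Q-P$, where $1-P$ is the part of $M$ strictly above the block
diagonal. If $z'=\widehat A_1\widehat A_2\widehat A_3z$, then
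\[ z_i'=z_i+\sum_{j\leq i}M_{ij}z_j+\sum_{j>i}M_{ij}z_j'\ , \]
that is, $z'=\Pi z$ where $\Pi=P^{-1}Q$. So $\pi(A)$ is the operator
induced by $\Pi$ on $U/\ker(\Pi-1)$. In passing to $B$ we keep $P$ and
replace $Q$ by $\lambda Q$, so $\pi(B)$ is the operator induced by
$\lambda\Pi$ on $U/\ker(\Pi-\lambda^{-1})$. Parts (b) and (c) follow on
decomposing $U$ into generalized eigenspaces of $\Pi$.
\end{proof}

\begin{proposition}\label{prop:Theta}
Let $A$ be an irreducible triple of involutions of dimension $4v$, with
$\rank(A_i-1)=2v$ for each $i$. Suppose that none of $\xi^{-1}$, $\xi^2$,
$-\xi^2$ is an eigenvalue of $\pi(A)$, and put $g=\dim\ker(\pi(A)+\xi)$.
Then
\[ C=\MC_\xi\bigl(-\xi^{-1}\MC_\xi(A)\bigr) \]
is an irreducible triple of involutions of dimension $12v-g$, and:
\begin{enumerate}
\item[(a)] $\rank(C_i-1)=4v$ and $\det C_i=1$.
\item[(b)] $\ker(\pi(C)-\xi)=\ker(\pi(C)^2-\xi^2)$, and this space has
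dimension $6v$.
\item[(c)] $C$ determines $A$ up to conjugacy. If $A$ is symmetric or
unitary, then so is $C$.
\end{enumerate}
\end{proposition}

\begin{proof}
The triple $B=\MC_\xi(A)$ has dimension $6v$. An involution $A_i$ acts as
$-1$ on the image of $A_i-1$, in every characteristic. So $B_i$ acts as
$-\xi\neq1$ on the image of $B_i-1$. It is therefore diagonalizable, with
eigenvalues $-\xi$ and $1$ of multiplicities $2v$ and $4v$. Hence
$B'=-\xi^{-1}B$ is admissible, the image of $B_i'-1$ has dimension $4v$,
and $B_i'$ acts on it as $-\xi^{-1}$. So $C$ is defined and irreducible,
and $C_i$ acts as $-1$ on the $4v$-dimensional image of $C_i-1$. This gives
$C_i^2=1$ and~(a).

Since $\pi(B')=-\xi^{-3}\pi(B)$, the $\xi^{-1}$-eigenspace of $\pi(B')$ is
the $(-\xi^2)$-eigenspace of $\pi(B)$. It has dimension $g$ by
lemma~\ref{lem:MC}(c), as $-\xi\neq1,\xi^{-1}$. So $C$ has dimension
$12v-g$. By lemma~\ref{lem:MC}(b), the eigenvalues of $\pi(C)$ are $6v$
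copies of $\xi$, $2v$ copies of $-\xi^{-1}$, and numbers $-\xi^{-1}\alpha$
with $\alpha$ an eigenvalue of $\pi(A)$. By lemma~\ref{lem:xi} and the
hypothesis, only the first $6v$ of these have square $\xi^2$. The
$\xi$-eigenspace has dimension at least $6v$ by lemma~\ref{lem:MC}(c), and
(b) follows.

Each of the three steps from $A$ to $C$ is invertible and commutes with
$\beta$ and $\dagger$. In the unitary case $\overline{\xi}=\xi^{-1}$, so
each also commutes with $A\mapsto\overline{A}{}^\vee$. This proves (c).
\end{proof}

\section{Induced triples}\label{sec:induced}

We now describe the triples to which proposition~\ref{prop:Theta} will be
applied. Geometrically, they are direct images of local systems on a
four-punctured sphere that have scalar monodromy at one puncture. Their
symmetry comes from the finiteness of the mapping class group of the
three-punctured sphere.

Let $V_\infty,V_1,V_2,V_3$ be copies of $k^v$, where $v\geq2$ and the
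subscripts $1,2,3$ are read modulo~$3$. For $X_1,X_2,X_3\in\GL(v,k)$,
define a triple of involutions $A=A[X_1,X_2,X_3]$ on the direct sum of
these four blocks as follows. The involution $A_i$ interchanges $V_\infty$
with $V_i$, and $V_{i-1}$ with $V_{i+1}$. It maps $V_\infty$ to $V_i$ by
$X_i$, and $V_{i-1}$ to $V_{i+1}$ by the scalar $\nu$. Clearly
$\rank(A_i-1)=2v$. Replacing every $X_i$ by $hX_ih'$, for fixed
$h,h'\in\GL(v,k)$, does not change the conjugacy class of $A$. The product
$\pi(A)$ preserves each block, and acts on $V_\infty,V_1,V_2,V_3$ by
\begin{equation}\label{eq:product}
\nu^{-1}X_1^{-1}X_3\ ,\qquad \nu^{-1}X_1X_2^{-1}\ ,\qquad \nu^3\ ,\qquad
\nu^{-1}X_2X_3^{-1}\ .
\end{equation}

\begin{lemma}\label{lem:moves}
If $A=A[X_1,X_2,X_3]$, then
\[ \beta A\cong A[X_2^{-1},X_1^{-1},X_3^{-1}]\quad\text{and}\quad
A^\dagger\cong A[X_3^{-\top},X_2^{-\top},X_1^{-\top}]\ . \]
In the unitary case,
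$\overline{A}{}^\vee\cong A[\overline{X}_3,\overline{X}_2,\overline{X}_1]$.
\end{lemma}

\begin{proof}
The involution $A_1A_2A_1$ maps $V_\infty$ to $V_2$ by $\nu^2X_1$, and
$V_3$ to $V_1$ by $\nu X_1X_2^{-1}$. Replace the coordinate $z$ on
$V_\infty$ by $\nu X_1z$, and then exchange the names of $V_\infty$ and
$V_3$. The triple $\beta A=(A_1A_2A_1,A_1,A_3)$ becomes
$A[\nu X_1X_2^{-1},\,\nu,\,\nu X_1X_3^{-1}]$, and we may remove the left
factor $\nu X_1$ from all three matrices. For the other two formulas,
exchange the names of $V_1$ and $V_3$, and in the last one use
$\overline\nu=\nu^{-1}$.
\end{proof}

A pair of matrices $(S,T)$ with $S^2=T^3=1$ is a representation of the
modular group $\PSL(2,\Z)=\Z/2*\Z/3$. Recall that the normal subgroup
$\Gamma(2)$ is generated by the words $(ST)^2$ and $(ST^{-1})^2$, and that
the quotient by it is the symmetric group of degree~$3$. Call a pair
$(S,T)$ in $\GL(v,k)$ with $S^2=T^3=1$ \emph{good} if
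\begin{enumerate}
\item[(i)] $\Gamma(2)$ acts irreducibly on $K^v$,
\item[(ii)] $(S^\top,T^\top)$ is conjugate to $(S,T)$, and
\item[(iii)] in the unitary case, $(\overline S,\overline T)$ is conjugate
to $(S,T^{-1})$.
\end{enumerate}

\begin{proposition}\label{prop:seed}
Let $(S,T)$ be good, and put $X_i=T^iST^i$. Then $A=A[X_1,X_2,X_3]$ is
irreducible and symmetric, and in the unitary case it is unitary. The
operator $\pi(A)$ is conjugate to the direct sum of $\nu^3I_v$ and three
copies of $\nu^{-1}(T^{-1}S)^2$. At most six conjugacy classes of good
pairs give the same conjugacy class of triples.
\end{proposition}

\begin{proof}
We have $X_i^{-1}=X_{-i}$ and $T^{-1}X_iT^{-1}=X_{i-1}$. Therefore
\[ (X_2^{-1},X_1^{-1},X_3^{-1})=(X_1,X_2,X_3)\ ,\quad
(X_3^{-1},X_2^{-1},X_1^{-1})=T^{-1}(X_1,X_2,X_3)T^{-1}\ . \]
By (ii), the matrices $X_i^{-\top}$ are simultaneously conjugate to the
$X_i^{-1}$, and in the unitary case so are the $\overline X_i$, by (iii).
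Lemma~\ref{lem:moves} now shows that $A$ is symmetric, and unitary in the
unitary case. The description of $\pi(A)$ follows from \eqref{eq:product},
since $X_1^{-1}X_3=X_2X_3^{-1}=(T^{-1}S)^2$ and
$X_1X_2^{-1}=T^{-1}(T^{-1}S)^2T$.

The group generated by $A$ permutes the four blocks transitively. Let $H$
be the kernel of this permutation action. If $\{i,j,l\}=\{1,2,3\}$, then
$A_iA_lA_j$ lies in $H$, and acts on $V_\infty$ as $X_i^{-1}X_j$ times a
scalar that depends only on the subscripts. Since $X_3^{-1}X_1=(ST)^2$ and
$X_3^{-1}X_2=(ST^{-1})^2$, condition (i) shows that $V_\infty$, and hence
each block, is an absolutely irreducible $H$-module. Condition (i) also
shows that $(T^{-1}S)^2$, which normally generates $\Gamma(2)$, is not
scalar. So $V_2$ is the only block on which $\pi(A)\in H$ is scalar. By
transitivity the four blocks are pairwise nonisomorphic $H$-modules, and so
$A$ is irreducible.

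The same argument shows that a conjugacy between the triples of two good
pairs preserves $V_2$, and hence $V_\infty$. So the two representations of
$\Gamma(2)$ are conjugate. By Schur's lemma, the representation of the
normal subgroup $\Gamma(2)$ determines $S$ and $T$ up to scalars. These
scalars are a square root and a cube root of unity.
\end{proof}

\section[The modular group]{Representations of the modular group}
\label{sec:modular}

In this section we produce many good pairs. The parameter $f$ below will
allow us to reach every large dimension $n$.

\begin{proposition}\label{prop:count}
Let $0\leq f\leq10$, and let $v$ be larger than a suitable absolute
constant. There are at least $q^{\,v^2/18-O(v)}$ conjugacy classes of good
pairs $(S,T)$ in $\GL(v,k)$ such that $\nu^{-1}(T^{-1}S)^2$ has an
$f$-dimensional eigenspace for $\nu^3$ and has none of the eigenvalues
$\xi^{-1}$, $\xi^2$, $-\xi^2$.
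\end{proposition}

Write $v=3m-j$ with $0\leq j\leq2$. The pairs will be built from two
symmetric $m\times m$ matrices $D$ and $E$ over $\F_q$. Since $\nu^2\neq1$,
the equations
\begin{equation}\label{eq:YZ}
Y+Z=E+2\ ,\qquad \nu^{-1}Y+\nu Z=D+\nu^3+\nu^{-3}
\end{equation}
define symmetric matrices $Y$ and $Z$ over $k$. Put
$L(\lambda)=\lambda Y+\lambda^2Z-\lambda^3-1$. Then $L(1)=E$ and
$L(\nu^2)=\nu^3D$, and so
\begin{equation}\label{eq:L}
L(\lambda)=\frac{\lambda\bigl((\lambda-1)\nu D+(\nu^2-\lambda)E\bigr)}
{\nu^2-1}-(\lambda-1)(\lambda-\nu^2)(\lambda+\nu^{-2})\ .
\end{equation}
Let $\Lambda\subset K^*$ be the set of roots of
\[ (\lambda^3-1)(\lambda^2-\nu^4)(\lambda^2+\nu^{-2})(\lambda^4-\nu^{14})\ .
\]
It has at most $11$ elements.

\begin{lemma}\label{lem:DE}
For large $m$, there are at least $q^{\,m^2/2-O(m)}$ pairs $(D,E)$ of
symmetric matrices over $\F_q$, pairwise nonconjugate over $k$, such that
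\begin{enumerate}
\item[(a)] $D$ and $E$ have no common invariant subspace in $K^m$ other
than $0$ and $K^m$,
\item[(b)] $\dim\ker D\geq f$ and $\dim\ker E\geq j$, and
\item[(c)] $\det L(\lambda)=(\lambda-1)^j(\lambda-\nu^2)^f\,\delta(\lambda)$
for a polynomial $\delta$ with no root in $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $q>11$, we can choose $d\in\F_q$ so that
\[ h(\lambda)=\frac{\lambda\nu d}{\nu^2-1}
-(\lambda-\nu^2)(\lambda+\nu^{-2}) \]
is nonzero for every $\lambda\in\Lambda$. Let $D_1$ be the block diagonal
matrix made of a zero block of size $f$, then $j$ copies of
$\left(\begin{smallmatrix}d&1\\1&0\end{smallmatrix}\right)$, and then a
nonzero $1\times1$ block that is not an eigenvalue of this $2\times2$
matrix. Its size is $s=f+2j+1\leq15$. Let $I$ be the set of the $f$ indices
of the zero block, and let $J$ consist of the first index of each
$2\times2$ block.

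Let $D_2$ be a symmetric matrix of size $m-s$ with irreducible
characteristic polynomial. To find one, write multiplication by a generator
of $\F_{q^{m-s}}$ in an orthonormal basis for a form
$\operatorname{Tr}(\alpha xy)$. Such a basis exists for even $q$ because
the form is not alternating, and for odd $q$ because $\alpha$ can be chosen
to make the discriminant a square. Put $D=D_1\oplus D_2$, acting on
$\F_q^m=N_1\oplus N_2$.

We take $E$ symmetric, with zero rows and columns at the indices in $J$.
Its block $E_{11}$ is diagonal. Its block $E_{21}\colon N_1\to N_2$ is a
fixed map whose kernel is exactly the span $N_J$ of the coordinate vectors
indexed by $J$. The entries of $E_{22}$ above the diagonal are arbitrary.
The diagonal entries $t_a$, for $a\notin J$, are still to be chosen.
Condition (b) holds in any case.

So does (a). Let $N\subseteq\F_q^m$ be invariant under $D$ and $E$.
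Invariance under $D$ implies that $N$ lies in $N_1$ or contains $N_2$. The
orthogonal complement of $N$ is also invariant, so we may assume that
$N\subseteq N_1$. Then $E_{21}N=0$, so $N\subseteq N_J$. But $D$ moves
every nonzero vector of $N_J$ out of $N_J$, so $N=0$. Thus the pair is
irreducible over $\F_q$. Its commuting algebra is a field that preserves a
$1$-dimensional eigenspace of $D$, so it is $\F_q$, and (a) follows.

By \eqref{eq:L}, the rows of $L(\lambda)$ indexed by $J$ are divisible by
$\lambda-1$, and those indexed by $I$ are divisible by $\lambda-\nu^2$.
Divide them by these factors to obtain $L^*(\lambda)$, and put
$\delta=\det L^*$. Fix $\lambda\in\Lambda$. The variable $t_a$ occurs only
in the $(a,a)$ entry of $L^*(\lambda)$, so $\delta(\lambda)$ has degree at
most~$1$ in each $t_a$. We claim that it is not the zero polynomial.

If $\lambda\neq\nu^2$, every $t_a$ has a nonzero coefficient in its entry.
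So the coefficient of $\prod_{a\notin J}t_a$ in $\delta(\lambda)$ is a
nonzero multiple of the principal minor on $J$, which is
$h(\lambda)^j\neq0$. If $\lambda=\nu^2$, the rows of $L^*(\lambda)$ outside
$I$ are nonzero multiples of the rows of $D$. They vanish in the columns
$I$, and form an invertible matrix in the other columns. So
$\delta(\lambda)$ is a nonzero multiple of the principal minor on $I$. Each
$t_a$ with $a\in I$ occurs in its entry with coefficient
$-\nu^2/(\nu^2-1)$, so this minor is not zero. This proves the claim.

The product of the $\delta(\lambda)$ over $\lambda\in\Lambda$ is thus a
nonzero polynomial of degree less than $q$ in each $t_a$. We can therefore
choose the $t_a$ in $\F_q$ so that (c) holds. We have found at least
$q^{\binom{m-15}{2}}$ matrices $E$ for a single $D$. The centralizer of $D$
in $\GL(m,k)$ has order at most $|k|^{m+225}$, and the count follows.
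\end{proof}

\begin{proof}[Proof of proposition~\ref{prop:count}]
Take $(D,E)$ from lemma~\ref{lem:DE}. On vectors $z=(z_1,z_2,z_3)$ in
$(k^m)^3$, with subscripts modulo $3$, define
\[ Tz=(z_3,z_1,z_2)\ ,\qquad Sz=(-z_1+Yz_2+Zz_3,\;z_2,\;z_3)\ , \]
and $(Mz)_i=-2z_i+Yz_{i+1}+Zz_{i+2}$. Then $S^2=T^3=1$, and $S-1=ba$, where
$az=(Mz)_1$ and $bx=(x,0,0)$. The kernel of $M$ is invariant under $T$ and
fixed pointwise by $S$. Our pair will be the one induced on
$V=(k^m)^3/\ker M$.

We first compute eigenvalues. The operator $R=T^{-1}S$ on $(k^m)^3$ is a
block companion matrix. Its characteristic polynomial is
$\pm\det L(\lambda)$, and its $\lambda$-eigenvectors are the vectors
$(x,\lambda x,\lambda^2x)$ with $L(\lambda)x=0$. By lemma~\ref{lem:DE}, its
eigenvalues in $\Lambda$ are $1$ and $\nu^2$, with algebraic and geometric
multiplicities $j$ and $f$ respectively. On $\ker M$ we have $R^3=1$, and
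$\nu^6\neq1$, so $\dim\ker M\leq j$. Hence $\ker M$ consists of the vectors
$(x,x,x)$ with $Ex=0$, and $\dim V=v$. On $V$, the only possible eigenvalue
of $R$ in $\Lambda$ is $\nu^2$, with both multiplicities equal to $f$. Now
if $\nu^{-1}\lambda^2$ is one of $\nu^3$, $\xi^{-1}$, $\pm\xi^2$, then
$\lambda\in\Lambda$. Moreover, $\nu^3=-\xi$ differs from $\xi^{-1}$ and
$\pm\xi^2$ by lemma~\ref{lem:xi}. This proves the assertions about
$\nu^{-1}R^2$.

Next we check conditions (ii) and (iii). The bilinear form
\[ \langle z,z'\rangle=\sum_i(Mz)_i^\top z'_{2-i}
=\sum_{i,l}z_i^\top H_{i+l}\,z'_l\ ,\qquad
(H_0,H_1,H_2)=(Y,Z,-2)\ , \]
is symmetric, with radical $\ker M$. The second expression shows that $T$
is self-adjoint. So is $S$, because
$\langle z,(S-1)z'\rangle=(az)^\top az'$. This gives (ii). In the unitary
case, $(\overline Z,\overline Y)$ is also a solution of \eqref{eq:YZ}, so
$Z=\overline Y$. Interchanging $z_2$ and $z_3$ then gives (iii).

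Regard $a$ and $b$ as maps from and to $V$. We have $aTb=Y$ and $aT^2b=Z$,
and these matrices generate the same algebra as $D$ and $E$. Let $V'$ be a
subspace invariant under $S$ and $T$, after extension of scalars to $K$.
Then $baV'\subseteq V'$, so $aV'$ is invariant under $Y$ and $Z$, and is
$0$ or $K^m$. In the first case $aT^iV'=0$ for all $i$, so $V'=0$. In the
second, $V'$ contains all the $T^ibK^m$ and is the whole space. So $(S,T)$
is absolutely irreducible and $a$ is surjective. Also $b$ is injective, by
the description of $\ker M$. Thus $S-1$ has rank $m$, and $(Y,Z)$ is
conjugate to the restriction of $\bigl((S-1)T,(S-1)T^2\bigr)$ to the image
of $S-1$. In particular, nonconjugate pairs $(D,E)$ give nonconjugate pairs
$(S,T)$. As $m\geq v/3$, we have the required number of them.

It remains to prove (i), for which we use Clifford's theorem over $K$. The
homogeneous components of the restriction to $\Gamma(2)$ are permuted
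transitively by the symmetric group of degree~$3$, in which $S$ is a
transposition. If there are $2$ or $6$ components, then $S$ moves all of
them, so $\rank(S-1)=v/2>m$, which is false. Suppose that there are $3$.
Then each has dimension $m$, and $S$ interchanges two of them, so it is
trivial on the third. The stabilizer of the third is generated by $S$ and
$(ST)^2$, so it acts there through a cyclic group. But it must act
irreducibly, a contradiction.

So there is one component. If it is reducible, then $V\otimes K$ is a
tensor product in which one factor is an irreducible projective
representation of the symmetric group of degree~$3$, of dimension greater
than~$1$ and hence equal to~$2$. The element $S$ is not scalar on this
factor, so every eigenspace of $S$ on $V$ has dimension at most $v/2$. This
contradicts $v-m>v/2$.
\end{proof}

\section[Generation]{Generation of the linear and unitary groups}
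\label{sec:generation}

Let $n$ be large. Choose $0\leq f\leq10$ and $v$ with $n=11v-3f$, so that
\begin{equation}\label{eq:ratio}
1/11\leq v/n<0.092\ .
\end{equation}
Apply proposition~\ref{prop:seed} to the pairs of
proposition~\ref{prop:count}. The resulting triples $A$ satisfy the
hypotheses of proposition~\ref{prop:Theta}, with $g=v+3f$. We obtain a set
$\mathcal{C}$ of pairwise nonconjugate, irreducible, symmetric triples of
involutions of dimension $12v-g=n$, with
\begin{equation}\label{eq:count}
|\mathcal{C}|\geq q^{\,v^2/18-O(v)}\geq q^{\,n^2/2178-O(n)}\ .
\end{equation}
Their entries have determinant $1$, and in the unitary case the triples are
unitary. So after conjugation we may assume that they lie in $\tG$. We will
show that almost all of them generate $\tG$.

We need the following information about maximal subgroups. The
alternatives are a coarse form of Aschbacher's theorem \cite{Aschbacher,KL}.
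Case (a) covers his classes $\mathcal{C}_1$ to $\mathcal{C}_3$, case (b)
covers $\mathcal{C}_4$, and case (c) covers $\mathcal{C}_5$ and
$\mathcal{C}_8$. Case (d) covers $\mathcal{C}_6$ and $\mathcal{C}_7$, by
inspection of their orders, and the almost simple subgroups, by Liebeck's
theorem \cite{Liebeck} that modulo scalars these have order at most
$\max\bigl(|k|^{3n},(n+2)!\bigr)$. The number of classes is bounded in
\cite{GLT}. These last two results depend on the classification of finite
simple groups.

\begin{theorem}\label{thm:maximal}
The group $\tG$ has $O(n^6+n\log\log q)$ conjugacy classes of maximal
subgroups. Each maximal subgroup $H$ satisfies one of the following.
\begin{enumerate}
\item[(a)] $H$ is reducible or imprimitive on $K^n$.
\item[(b)] There is a decomposition $K^n=V'\otimes V''$, with both factors
of dimension at least $2$, such that each element of $H$ has the form
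$h'\otimes h''$.
\item[(c)] There are $\sigma\in\Aut(k)$ and $\gamma\in\GL(n,k)$ such that
either $\sigma\neq1$ and $\gamma h^\sigma\gamma^{-1}\in k^*h$ for all
$h\in H$, or we are in the linear case and
$\gamma h^\sigma\gamma^{-1}\in k^*h^{-\top}$ for all $h\in H$.
\item[(d)] $|H|\leq q^{O(n\log n)}$.
\end{enumerate}
\end{theorem}

The large eigenspaces created by convolution rule out the first three
cases.

\begin{lemma}\label{lem:exclude}
No triple $C\in\mathcal{C}$ lies in a subgroup satisfying {\rm(a)},
{\rm(b)}, or {\rm(c)} of theorem~\ref{thm:maximal}.
\end{lemma}

\begin{proof}
Put $\pi=\pi(C)$. By proposition~\ref{prop:Theta}, each $C_i$ has a fixed
space of dimension $n-4v$, and $\pi$ has a $\xi$-eigenspace of dimension
$6v$. Both dimensions exceed $n/2$.

Consider (a). Since $C$ is irreducible, we may suppose that it permutes
transitively the summands of a decomposition of $K^n$ into $\ell\geq2$
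subspaces of dimension $n/\ell$. Define the \emph{index} of a permutation
of the summands to be $\ell$ minus its number of cycles. An eigenvector is
determined by its components in one summand from each cycle. So by
\eqref{eq:ratio}, each $C_i$ has index at most $4v\ell/n<0.368\,\ell$, and
$\pi$ has index at most $(1-6v/n)\ell<0.455\,\ell$. The permutations
induced by $C_1,C_2,C_3,\pi^{-1}$ have product $1$ and generate a
transitive group. By the Riemann--Hurwitz formula, their indices sum to at
least $2\ell-2$. Hence $2\ell-2<1.56\,\ell$, and $\ell\leq4$.

If $\ell=2$ all four indices are $0$, and if $\ell=4$ all are at most $1$.
In both cases the sum is too small. If $\ell=3$ all four must equal $1$, so
$\pi$ interchanges two summands. As $6v>n/3$, some $\xi$-eigenvector of
$\pi$ has a nonzero component $z$ in one of these two. Since $\pi^2$
preserves each summand, $\pi^2z=\xi^2z$. But $z$ is not an eigenvector of
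$\pi$, contrary to proposition~\ref{prop:Theta}(b).

Consider (b). For an operator $h$ with $h^2=1$ on a space of dimension $r$,
put
\[ \tau(h)=\bigl|1-2\rank(h-1)/r\bigr|\ . \]
In odd characteristic, $r\tau(h)$ is the absolute difference of the
dimensions of the two eigenspaces of $h$. In characteristic~$2$ it is the
number of Jordan blocks of size~$1$. In both cases $\tau(-h)=\tau(h)$ and
$\tau(h'\otimes h'')=\tau(h')\tau(h'')$. Suppose that
$C_i=C_i'\otimes C_i''$. After rescaling, all the factors have square~$1$,
and the triples $C'$ and $C''$ are irreducible. Choose signs so that each
$\pm C_i'-1$ has rank at most half of $\dim V'$. The images of these three
operators span $V'$, by irreducibility. This says that
$\sum\tau(C_i')\leq1$, and so $\prod\tau(C_i')\leq3^{-3}$. The same holds
for $C''$, and therefore $\prod\tau(C_i)\leq9^{-3}$. But
$\tau(C_i)=1-8v/n>1/4$ for each $i$, a contradiction.

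Consider (c). The only eigenspace of $C_i$ of dimension greater than $n/2$
is its fixed space, so the scalars that occur in (c) for $h=C_i$ equal~$1$.
Hence $\pi^\sigma$ is conjugate to $\pi$ or to $\pi^{-\top}$. Comparing the
eigenspaces of dimension greater than $n/2$, we get $\xi^\sigma=\xi$ with
$\sigma\neq1$, or $\xi^\sigma=\xi^{-1}$ in the linear case. Both are
excluded by lemma~\ref{lem:xi}.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:main}]
By lemma~\ref{lem:exclude}, a triple in $\mathcal{C}$ that does not
generate $\tG$ lies in a maximal subgroup satisfying (d) of
theorem~\ref{thm:maximal}. Up to conjugacy, the total number of triples in
such subgroups is at most
\[ O(n^6+n\log\log q)\cdot q^{O(n\log n)}=q^{O(n\log n)}\ . \]
By \eqref{eq:count}, this is less than $|\mathcal{C}|/2$ once $n$ exceeds
an absolute constant. Applying lemma~\ref{lem:characteristic} to the
remaining triples gives $c(G)\geq q^{\,n^2/2178-O(n)}$. Since
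$|G|<q^{n^2}$, this exceeds $|G|^{1/2200}$ for large $n$.
\end{proof}

\begin{proof}[Proof of corollary~\ref{coro:main}]
The intersection of $t$ distinct characteristic subgroups of $F_2$ with
quotient $G$ is characteristic, and it has quotient $G^t$ because $G$ is
nonabelian and simple. This gives (a). Part (b) follows from
$c(G)\leq w(G)\leq|G|$. For (c), choose a generating pair for each of the
$c(G)$ characteristic subgroups. The group $\tG$ has $O(q^{n})$ conjugacy
classes \cite{FG}, so at least $q^{\,n^2/2178-O(n)}$ of these pairs have
conjugate commutators in $\tG$. We may conjugate the pairs to make their
commutators equal. Their number exceeds $|G|^{1/2200}$ if $n_0$ was chosen
large enough.
\end{proof}

\section[Questions]{Questions}\label{sec:questions}

Our examples do not settle the first question of \cite{MW1}, whether all
actions above the minimal genus are equivalent, which for simple groups is
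essentially Wiegold's conjecture. Indeed, finite simple groups have spread
at least two \cite{BGK}, so the argument of \cite[corollary~5.2]{MW1} shows
that all the actions of $G$ constructed here become equivalent after one
elementary stabilization.

In the minimal genus, our method needs a scalar $\xi$ that differs from its
inverse. This excludes the smallest fields, and it prevents the triples
from preserving a bilinear form.

\medskip\noindent\emph{Question 1:} Is there an $\epsilon>0$ such that
$c(G)\geq|G|^\epsilon$ for every finite simple classical group $G$ of large
rank?\medskip

We know of no counterpart of middle convolution for permutation
representations. For the alternating group of degree $n$, Higman's
invariant takes only $e^{O(\sqrt n)}$ values.

\medskip\noindent\emph{Question 2:} Does the number of weak equivalence
classes of minimal genus actions of the alternating group of degree $n$
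grow at least exponentially with $n$?\medskip

Finally, the exponents in corollary~\ref{coro:main}(b) are far apart.

\medskip\noindent\emph{Question 3:} For fixed $q$ and $G=\PSL(n,q)$, does
$\log w(G)/\log|G|$ converge as $n\to\infty$, and if so, to what?

\end{document}
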